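\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{hyp}{Hypothesis $\mathfrak{C}$}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Minimal time for the global controllability of KdV]{A minimal time for the global null controllability of the Korteweg-de Vries equation}
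\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Korteweg-de Vries equation on a bounded interval, with a constant or piecewise constant main coefficient, controlled by the left Dirichlet datum or by a force supported away from the right endpoint. We prove that small-time global null controllability fails, however large the controls are. More precisely, there is a finite and positive threshold $T_*$ such that every initial state can be driven to rest in any time larger than $T_*$, while this is false in any smaller time. With the boundary control, every nonzero state needs a positive time, which is of exact order $|\log r|^{-2}$ as its amplitude $r$ tends to zero, and no state can be steered even approximately to a different one in arbitrarily small time. The obstruction comes from a monotonicity formula for the Lax pair which does not involve the control or the size of the solution.
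\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix $L>0$, a partition $0=a_0<a_1<\dots<a_N=L$, and a coefficient $p$ equal to a constant $p_k>0$ on each $(a_k,a_{k+1})$. This article is about the controlled Korteweg-de Vries (KdV) equation
\begin{align}\label{eq:kdv}
\left\{\begin{array}{rl}
y_t+p(x)y_{xxx}+y_x+yy_x=\one_\omega v, & (t,x)\in(0,T)\times(0,L),\\
y(t,0)=h(t),\quad y(t,L)=y_x(t,L)=0, & t\in(0,T),\\
y(0,x)=y_0(x), & x\in(0,L),
\end{array}\right.
\end{align}
for a real-valued $y$, with the transmission conditions of Cr\'epeau \cite{Cre16}:
\begin{align}\label{eq:tc}\tag{TC}
y,\quad \sqrt p\,y_x\quad\text{and}\quad p\,y_{xx}\quad\text{are continuous at }a_1,\dots,a_{N-1}.
\end{align}
The choice $N=1$, $p\equiv1$ gives the classical equation. To our knowledge the main results below are new in that case too.

System \eqref{eq:kdv} describes long waves in a channel, driven by a wavemaker at the left end or by a localized force. It is \emph{locally} controllable to the trajectories in every time $T>0$. For constant $p$ this is due to Rosier \cite{Ros04} and Glass and Guerrero \cite{GG08} for the control $h$, and to Capistrano-Filho, Pazoto and Rosier \cite{CPR15} for the control $v$. Loyola \cite{Loy25} extended the last result to piecewise constant $p$ under a monotonicity condition.

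We ask whether the smallness assumption in these theorems can be removed. There are reasons to expect so. The linear equation is null controllable in any time, there is no maximum principle, and large solitons cross the interval as fast as one wishes. We show that the answer is nevertheless negative, and we determine what holds instead.

\subsection{Main results}
We make no assumption on the values $p_k$ or on $L$. The control acts as follows.

\begin{hyp}
We are in one of the following two configurations.
\begin{itemize}
\item[(B)] \emph{Boundary control}: $v=0$ and $h$ is free. We set $b:=0$.
\item[(I)] \emph{Internal control}: $h=0$ and $v\in L^2((0,T)\times\omega)$ is free, where $\omega\subset(0,L)$ is open and non-empty, with $b:=\sup\omega<L$.
\end{itemize}
\end{hyp}

A \emph{trajectory} is a solution $y\in C([0,T];L^2(0,L))\cap L^2(0,T;H^1(0,L))$ of \eqref{eq:kdv}-\eqref{eq:tc} for some control; see Definition \ref{def:sol}. The size of the control is never restricted.

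\subsubsection{Monotonicity formula}
Set $\vr_*:=\sqrt{p_{N-1}}$ and $\ell_0:=(L-\max\{b,a_{N-1}\})/\vr_*$. To a state $q\in L^2(0,L)$ we attach the solution $\psi_q$ of
\begin{align}\label{eq:psi}
\psi''(s)+\Big(\frac14+\frac16\,q(L-\vr_*s)\Big)\psi(s)=0\ \text{ in }(0,\ell_0),\qquad \psi(0)=0,\quad\psi'(0)=1,
\end{align}
and the quantities
\begin{align*}
\M_\ell(q):=\int_0^\ell\Big(1-\frac s\ell\Big)^4\psi_q(s)^2\,ds,\qquad 0<\ell\le\ell_0 .
\end{align*}

\begin{theorem}\label{thm:mono}
Assume Hypothesis $\mathfrak C$. For every trajectory $y$ and every $\ell\in(0,\ell_0]$, the function $t\mapsto\M_\ell(y(t))$ is absolutely continuous and
\begin{align}\label{eq:mono}
\vr_*\frac{d}{dt}\M_\ell(y(t))+\frac2\ell\,\M_\ell(y(t))\le4 .
\end{align}
\end{theorem}

The functional $\M_\ell$ is almost zero at a large positive constant state and is positive at the zero state. Since its growth rate is bounded, passing from the first state to the second takes a definite time. Moreover, \eqref{eq:mono} gives $\M_\ell(y(t))\le\max\{\M_\ell(y_0),2\ell\}$. As $\M_\ell$ is continuous on $L^2(0,L)$ and unbounded on the negative constants, the set of all states ever reachable from $y_0$ is not dense.

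\subsubsection{Rigidity in small time}
The obstruction is not limited to large states. In a short time, a control either has an exponentially small effect to the right of the control region, or it produces a very large final state.

\begin{theorem}\label{thm:rigid}
Assume Hypothesis $\mathfrak C$ and let $b<b'<L$. There exists $c>0$ with the following property. Let $0<T\le c$ and $\norm{y_0}_{L^2(0,L)}\le c/\sqrt T$, and let $\bar y$ be the uncontrolled solution issued from $y_0$. Then every trajectory $y$ issued from $y_0$ satisfies
\begin{align*}
\norm{y(T)}_{L^2(b,L)}>\frac{c}{\sqrt T}\qquad\text{or}\qquad \max_{0\le t\le T}\norm{y(t)-\bar y(t)}_{L^2(b',L)}\le e^{-c/\sqrt T}.
\end{align*}
\end{theorem}

\begin{corollary}\label{cor:rigid}
Assume Hypothesis $\mathfrak C$, and let $y_0,y_1\in L^2(0,L)$ have different restrictions to $(b,L)$. There exists $\tau>0$ such that $\norm{y(T)-y_1}_{L^2(0,L)}\ge\tau$ for every $T\le\tau$ and every trajectory $y$ issued from $y_0$.
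\end{corollary}

In configuration (B) this applies to any two distinct states. In particular, the only initial state that can be steered to a given trajectory in arbitrarily small time is the initial state of that trajectory.

\subsubsection{Minimal time of null controllability}
For $y_0\in L^2(0,L)$, let $\T(y_0)$ be the infimum of the times $T>0$ for which some trajectory satisfies $y(0)=y_0$ and $y(T)=0$. Put
\begin{align*}
T_*:=\sup_{y_0\in L^2(0,L)}\T(y_0).
\end{align*}
The system is globally null controllable in time $T$ if $T>T_*$, and it is not if $T<T_*$.

\begin{theorem}\label{thm:time}
Assume Hypothesis $\mathfrak C$.
\begin{enumerate}
\item The threshold $T_*$ is positive and finite. More precisely,
\begin{align*}
\vr_*\int_0^{\ell_0}\Big(1-\frac{s}{\ell_0}\Big)^4\sin^2\frac s2\,ds\le T_*<+\infty .
\end{align*}
\item If $y_0$ does not vanish identically on $(b,L)$, then $\T(y_0)>0$.
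\item For every such $y_0$ there exists $C>1$ such that
\begin{align*}
\frac{1}{C|\log r|^2}\le\T(ry_0)\le\frac{C}{|\log r|^2},\qquad 0<r<1/C .
\end{align*}
\end{enumerate}
\end{theorem}

The main step in the proof of Theorem \ref{thm:rigid} is to bound a trajectory in terms of its two endpoints only. A fast soliton sent by the control brings a zero of $\psi_{y(t)}$ close to $x=L$. Using \eqref{eq:mono} forward from $t=0$ and backward from $t=T$, we show that such a zero cannot escape before time $T$. So, if the final state is not very large, $\psi_{y(t)}$ stays positive in a layer of width comparable to $T^{1/3}$. In that layer $y$ is a Miura transform, and its energy flux is coercive. The conservation law for the mass of $y$ then carries the resulting bound across the interfaces, up to the control region.

\subsection{Comments on earlier work}
Besides the local theorems quoted above, Xiang \cite{Xia18} proved small-time local stabilization in configuration (B) for constant $p$. Large data can be brought to rest by combining the local theorems with the decay produced by a localized damping, see Perla Menzala, Vasconcellos and Zuazua \cite{PVZ02}, Pazoto \cite{Paz05}, and Rosier and Zhang \cite{RZ06}. The time obtained in this way grows with the size of the data. Chapouly \cite{Cha09} obtained small-time global controllability with two additional controls, the right Dirichlet datum and a force which is uniform in space. Theorem \ref{thm:time} shows that these two cannot both be removed. Rosier's article \cite{Ros04} also contains a global uncontrollability result, about the generation of large waves. The non-density statement following Theorem \ref{thm:mono} is in its spirit.

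For the viscous Burgers equation a similar picture is known. Fern\'andez-Cara and Guerrero \cite{FG07} found a minimal time of order $|\log r|^{-1}$ for data of size $r$, and Guerrero and Imanuvilov \cite{GI07} disproved small-time global null controllability with boundary controls. Those proofs use parabolic comparison principles, which are not available for \eqref{eq:kdv}.

For KdV with a right Neumann control, obstructions to local controllability occur at the critical lengths of Rosier \cite{Ros97}; see Coron, Koenig and Nguyen \cite{CKN24}, Niu and Xiang \cite{NX25}, and Zhuo and Liu \cite{ZL26}. The last of these works is the closest to ours in method. It shows that the Dirichlet eigenvalues of the Lax operator \cite{Lax68} cannot cross $1/4$ when $y$ vanishes at both endpoints. For small controls, it also builds a monotone moment from conservation laws for $f^{\pm2}$, where $f$ solves the Lax pair. We use the same spectral value and the same kind of conservation law. In our setting, however, the linearized system is null controllable, the eigenvalue count is not conserved, and the controls are arbitrarily large. The new ingredients are inequality \eqref{eq:mono}, the confinement of the zeros of $\psi$, and the a priori bound which follows from them.

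\subsection{Organization of the article}
Section \ref{S2} fixes the notion of solution. Theorem \ref{thm:mono} is proved in Section \ref{S3}, Theorem \ref{thm:rigid} and its corollary in Section \ref{S4}, and Theorem \ref{thm:time} in Section \ref{S5}. Section \ref{S6} discusses the scope of the results. Two auxiliary lemmas are proved in the appendix.

\subsubsection{Notation}
The letter $C$ denotes positive constants which may change from line to line. They may depend on $p$, $L$, $\omega$ and on fixed points and cutoff functions. Unless stated otherwise, they do not depend on the time, the solution or the control.

\section{Well-posedness and energy identities}\label{S2}

\subsection{Straightening the interfaces}
We take as a new variable the multiplier of \cite{Cre16}. Let
\begin{align*}
z(x):=\int_0^x\frac{dx'}{\sqrt{p(x')}},\qquad \Lambda:=z(L),\qquad\beta:=z(b),\qquad \vr(z(x)):=\sqrt{p(x)}.
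\end{align*}
Then \eqref{eq:tc} says that $y$, $y_z$ and $y_{zz}$ are continuous, and \eqref{eq:kdv} becomes
\begin{align}\label{eq:kdvz}
\vr y_t+y_{zzz}+y_z+yy_z=f\ \text{ in }(0,T)\times(0,\Lambda),\qquad y(t,\Lambda)=y_z(t,\Lambda)=0,
\end{align}
with $y(t,0)=h(t)$ and $f=\vr\one_\omega v$. Note that $f=0$ on $(\beta,\Lambda)$, and that $\vr=\vr_*$ on $(\Lambda-\ell_0,\Lambda)\subset(\beta,\Lambda)$.

From now on, function spaces refer to the variable $z$. We write $\norm{w}^2:=\int_0^\Lambda\vr w^2dz$, which is the square of the original $L^2(0,L)$ norm, and
\begin{align*}
\X_T:=C([0,T];L^2(0,\Lambda))\cap L^2(0,T;H^1(0,\Lambda)).
\end{align*}
If $u(\Lambda)=0$, then $\norm{u}_{L^\infty}^2\le2\norm{u}_{L^2}\norm{u_z}_{L^2}$. Hence, for $u,w\in\X_T$ vanishing at $z=\Lambda$,
\begin{align}\label{eq:bilinear}
\norm{uw_z}_{L^1(0,T;L^2)}\le CT^{1/4}\norm{u}_{\X_T}\norm{w}_{\X_T}.
\end{align}

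\begin{definition}\label{def:sol}
Let $F\in L^1(0,T;L^2(0,\Lambda))$. A function $w\in\X_T$ solves
\begin{align}\label{eq:lin}
\vr w_t+w_{zzz}+w_z=F,\qquad w(t,\Lambda)=w_z(t,\Lambda)=0,
\end{align}
if $w(\cdot,\Lambda)=0$ and, for every $\phi\in H^2(0,\Lambda)$ with $\phi(0)=\phi'(0)=\phi(\Lambda)=0$,
\begin{align*}
\frac d{dt}\int_0^\Lambda\vr w\phi\,dz+\int_0^\Lambda w_z(\phi''+\phi)\,dz=\int_0^\Lambda F\phi\,dz\quad\text{in }\mathcal D'(0,T).
\end{align*}
A trajectory is a function $y\in\X_T$ which solves \eqref{eq:lin} with $F=f-yy_z$, where $v$ and $h:=y(\cdot,0)\in L^2(0,T)$ obey Hypothesis $\mathfrak C$.
\end{definition}

Let $w^n$ and $F^n$ be mollifications of $w$ and $F$ in time, on an interval $[t_1,t_2]\subset(0,T)$. The equation shows that $w^n$ is smooth in time with values in $H^3(0,\Lambda)$. It solves \eqref{eq:lin} with source $F^n$, and both boundary conditions hold pointwise. Moreover $w^n\to w$ in $C([t_1,t_2];L^2)\cap L^2(t_1,t_2;H^1)$ and $F^n\to F$ in $L^1(t_1,t_2;L^2)$. This justifies the usual identities \cite{Kat83,Ros97}.

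\begin{lemma}\label{lem:id}
Let $w$ solve \eqref{eq:lin}, and let $\chi,\phi\in C^3([0,\Lambda])$ with $\phi(0)=\phi(\Lambda)=0$. If $w(\cdot,0)=0$, then $w$ has a trace $w_z(\cdot,0)\in L^2(0,T)$ and
\begin{align}
\frac d{dt}\int\vr\chi w^2+3\int\chi'w_z^2+\chi(0)w_z(t,0)^2&=\int(\chi'''+\chi')w^2+2\int\chi wF,\label{eq:energy}\\
\frac d{dt}\int\vr\phi w+\phi'(0)w_z(t,0)&=\int(\phi'''+\phi')w+\int\phi F.\label{eq:mass}
\end{align}
If $\chi$ and $\phi$ vanish near $0$, these identities hold without the trace terms, whatever $w(\cdot,0)$ is.
\end{lemma}

\begin{proof}
Integrate by parts for $w^n$ and let $n\to\infty$. When $w(\cdot,0)=0$, identity \eqref{eq:energy} with $\chi=1$, applied to $w^n-w^m$, shows that the traces $w^n_z(\cdot,0)$ converge in $L^2(t_1,t_2)$. Applied to $w^n$, it bounds their limit independently of $t_1$ and $t_2$.
\end{proof}

\subsection{Cauchy problem}\label{S2:cauchy}
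We recall the standard theory; see \cite{Ros97,Cre16} and \cite[Section 2]{Loy25}. The operator
\begin{align*}
A:=-\vr^{-1}(\partial_z^3+\partial_z),\qquad D(A):=\{w\in H^3(0,\Lambda):\ w(0)=w(\Lambda)=w'(\Lambda)=0\},
\end{align*}
is closed, densely defined and dissipative for $\norm{\cdot}$. The reflection $z\mapsto\Lambda-z$ turns its adjoint into the operator of the same form with coefficient $\vr(\Lambda-\cdot)$. Hence $A$ generates a contraction semigroup $S(t)$. By \eqref{eq:energy} with $\chi=1+z$, a solution of \eqref{eq:lin} with $w(\cdot,0)=0$ satisfies
\begin{align}\label{eq:linest}
\norm{w}_{\X_T}\le C\big(\norm{w(0)}+\norm{F}_{L^1(0,T;L^2)}\big),\qquad T\le1.
\end{align}

Estimates \eqref{eq:bilinear} and \eqref{eq:linest}, applied to a difference on short time intervals, show that a trajectory is determined by $(y_0,h,v)$. When $h=0$, they also give a local solution of \eqref{eq:kdvz} by contraction. This works for a given $f\in L^1(0,T;L^2)$, and also for a damping $f=-K\one_Oy$ with $K\ge0$ and $O$ an interval. The solution is global because
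\begin{align}\label{eq:L2}
\frac d{dt}\norm{y}^2+y_z(t,0)^2=2\int fy .
\end{align}
In the damped case, $\norm{y}_{\X_1}$ is bounded in terms of $K$ and $\norm{y_0}$.

Finally, let $y_{\rm lin}$ solve the linear problem with the same data $(y_0,f)$, and put $\nu:=\norm{y_0}+\norm{f}_{L^1(0,T;L^2)}$. The contraction argument provides $\nu_0>0$ such that, for $T\le1$ and $\nu\le\nu_0$,
\begin{align}\label{eq:small}
\norm{y}_{\X_T}\le C\nu,\qquad\norm{y-y_{\rm lin}}_{\X_T}\le C\nu^2 .
\end{align}

\section{A monotonicity formula}\label{S3}

Let $y$ be a trajectory. In this section we use the variable $s=\Lambda-z\in(0,\ell_0)$, which is the one in \eqref{eq:psi}. The equation reads
\begin{align*}
\vr_*y_t=y_{sss}+y_s+yy_s,\qquad y=y_s=0\ \text{ at }s=0 .
\end{align*}
We put $\psi(t,\cdot):=\psi_{y(t)}$, so that $\psi_{ss}=-V\psi$ with $V:=\frac14+\frac y6$. The Volterra form of \eqref{eq:psi} shows that $q\mapsto\psi_q$ is smooth from $L^2$ to $H^2(0,\ell_0)$. In particular $\psi\in C([0,T];H^2(0,\ell_0))$.

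\subsection{Evolution of $\psi$}
At the spectral value $1/4$, the two boundary conditions on $y$ make the normalization in \eqref{eq:psi} compatible with the time part of the Lax pair.

\begin{lemma}\label{lem:lax}
We have $\psi\in H^1(0,T;L^2(0,\ell_0))$ and
\begin{align}\label{eq:lax}
\vr_*\psi_t=\tfrac13y\psi_s-\tfrac16y_s\psi .
\end{align}
Consequently $\vr_*(\psi^2)_t+J_s=0$, where
\begin{align}\label{eq:flux}
J:=4\psi_s^2+\Big(1+\frac y3\Big)\psi^2=6\psi_s^2+\frac12\psi^2-(\psi^2)_{ss},\qquad J(t,0)=4 .
\end{align}
\end{lemma}

\begin{proof}
First let $y$ be any function which is smooth in time with values in $H^3$ and satisfies $y=y_s=0$ at $s=0$. Denote by $B$ the right-hand side of \eqref{eq:lax}. Using $\psi_{ss}=-V\psi$, we compute
\begin{align*}
B_s=\tfrac16y_s\psi_s-\tfrac13yV\psi-\tfrac16y_{ss}\psi,\qquad B_{ss}+VB=-\tfrac16(y_{sss}+y_s+yy_s)\psi .
\end{align*}
We also have $\psi_{tss}+V\psi_t=-\frac16y_t\psi$. Thus $D:=\vr_*\psi_t-B$ solves
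\begin{align*}
D_{ss}+VD=-\tfrac16(\vr_*y_t-y_{sss}-y_s-yy_s)\psi,\qquad D=D_s=0\ \text{ at }s=0 .
\end{align*}
Apply this to the mollifications $y^n$ of a trajectory. The expression in parentheses equals $(yy_s)^n-y^ny^n_s$, which tends to zero in $L^1(t_1,t_2;L^2)$ by \eqref{eq:bilinear}. The potentials are bounded in $L^\infty(t_1,t_2;L^2)$, so Gr\"onwall's lemma in $s$ gives $D^n\to0$ in $L^1(t_1,t_2;L^2)$. Hence \eqref{eq:lax} holds in the sense of distributions. Its right-hand side lies in $L^2((0,T)\times(0,\ell_0))$, which gives the regularity of $\psi$.

For almost every $t$ we have $J(t,\cdot)\in H^1$, and $\psi_{ss}=-V\psi$ yields
\begin{align*}
J_s=-\tfrac23y\psi\psi_s+\tfrac13y_s\psi^2=-2\psi B .
\end{align*}
The second expression for $J$ follows from $(\psi^2)_{ss}=2\psi_s^2-2V\psi^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mono}}
The second expression for $J$ in \eqref{eq:flux} does not contain $y$, and the quartic weight turns it into a sum of squares. Let $\xi:=\ell-s$. By Lemma \ref{lem:lax},
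\begin{align*}
\vr_*\frac{d}{dt}\int_0^\ell\xi^4\psi^2ds=4\ell^4-4\int_0^\ell\xi^3J\,ds .
\end{align*}
Since $\psi$ vanishes at $s=0$ and $\xi$ vanishes at $s=\ell$, integration by parts gives
\begin{align*}
\int_0^\ell\xi^3(\psi^2)_{ss}\,ds=6\int_0^\ell\xi\psi^2ds,\qquad
\int_0^\ell\xi\,|(\xi\psi)_s|^2ds=\int_0^\ell\big(\xi^3\psi_s^2-\xi\psi^2\big)ds .
\end{align*}
We obtain the identity
\begin{align*}
\vr_*\frac{d}{dt}\int_0^\ell\xi^4\psi^2ds+24\int_0^\ell\xi\,|(\xi\psi)_s|^2ds+2\int_0^\ell\xi^3\psi^2ds=4\ell^4 .
\end{align*}
Dividing by $\ell^4$ and using $\xi^3\ge\xi^4/\ell$, we get \eqref{eq:mono}.\qed

\section{Rigidity in small time}\label{S4}

Throughout this section $y$ is a trajectory on $[0,T]$, and
\begin{align*}
\ve:=(T/\vr_*)^{1/3},\qquad\ell:=30\ve .
\end{align*}
By Theorem \ref{thm:mono}, each functional $\M_\lambda(y(t))$, $0<\lambda\le\ell_0$, increases by at most $4\ve^3$ on any subinterval of $[0,T]$.

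\subsection{Estimates near the right endpoint}
In the next two lemmas we assume that
\begin{align}\label{eq:ends}
\ell\le\min\{1,\ell_0\}\qquad\text{and}\qquad\norm{y(t)}_{L^2(\Lambda-\ell,\Lambda)}\le\ell^{-3/2}\ \text{ for }t=0\text{ and }t=T .
\end{align}
Nothing is assumed at intermediate times.

\begin{lemma}\label{lem:nodal}
Under \eqref{eq:ends}, $\psi(t,s)>0$ for all $t\in[0,T]$ and $s\in(0,\ve]$.
\end{lemma}

\begin{proof}
\emph{Step 1. The endpoints.} For $t\in\{0,T\}$ we have
\begin{align*}
\int_0^\ell s|V|\,ds\le\frac18+\frac1{6\sqrt3}<\frac14,\qquad\frac{\psi(s)}s-1=-\int_0^s\Big(1-\frac rs\Big)V(r)\psi(r)\,dr .
\end{align*}
It follows that $\frac23s\le\psi(t,s)\le\frac43s$ on $[0,\ell]$. Since $\int_0^1(1-r)^4r^2dr=\frac1{105}$,
\begin{align*}
\M_{2\ve}(y(0))\le\frac{16}{945}(2\ve)^3,\qquad\M_\ell(y(T))\ge\frac4{945}\ell^3\ge114\ve^3 .
\end{align*}
We use Theorem \ref{thm:mono} on $[0,t]$ for the first quantity and on $[t,T]$ for the second. For every $t\in[0,T]$ this gives
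\begin{align}\label{eq:twosided}
\int_0^\ve\psi(t,s)^2ds\le16\M_{2\ve}(y(t))\le67\ve^3,\qquad
\int_0^\ell\psi(t,s)^2ds\ge\M_\ell(y(t))\ge110\ve^3 .
\end{align}

\emph{Step 2. The first nodal interval.} Let $\gamma(t)$ be the first zero of $\psi(t,\cdot)$ in $(0,\ell)$, with $\gamma(t):=\ell$ if there is none. We have $\psi\in C([0,T];C^1([0,\ell]))$ and $\psi_s(t,0)=1$, and all the zeros of $\psi(t,\cdot)$ are simple. Hence $\gamma$ is positive and continuous. Set
\begin{align*}
\mathcal N(t):=\int_0^{\gamma(t)}\psi(t,s)^2ds .
\end{align*}
If $\gamma(t_0)<\ell$, there exists $s_1>\gamma(t_0)$ such that $\mathcal N(t)=\int_0^{s_1}\max\{\psi,0\}^2ds$ for $t$ close to $t_0$. By Lemma \ref{lem:lax}, $\mathcal N$ is absolutely continuous near $t_0$, and
\begin{align}\label{eq:nodalmass}
\vr_*\mathcal N'(t)=J(t,0)-J(t,\gamma(t))=4-4\psi_s(t,\gamma(t))^2\le4 .
\end{align}

Suppose that $\gamma(t_1)\le\ve$ for some $t_1$. Since $\gamma(T)=\ell$ by Step 1, there is a first time $t_2\in(t_1,T]$ with $\gamma(t_2)=\ell$. Then \eqref{eq:twosided} and \eqref{eq:nodalmass} give
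\begin{align*}
110\ve^3\le\mathcal N(t_2)\le\mathcal N(t_1)+4\ve^3\le71\ve^3,
\end{align*}
which is absurd.
\end{proof}

Positivity of $\psi$ allows us to use the Miura transformation \cite{Miu68}.

\begin{lemma}\label{lem:wall}
Under \eqref{eq:ends}, and with $W:=(\Lambda-\ve/2,\Lambda)$, we have $\int_0^T\!\int_Wy^2\,dz\,dt\le C$.
\end{lemma}

\begin{proof}
Fix a nonnegative $\eta\in C_c^\infty(1/2,1)$ with $\int\eta^6=1$, and let $\chi(z):=\int_{(\Lambda-z)/\ve}^\infty\eta^6dr$. Then $\chi=1$ on $W$ and $\chi=0$ for $z\le\Lambda-\ve$. With $r=(\Lambda-z)/\ve$, we have $\chi'=\ve^{-1}\eta(r)^6$ and $|\chi'''+\chi'|\le C\ve^{-3}\eta(r)^4$. Identity \eqref{eq:energy} reads
\begin{align*}
\vr_*\frac d{dt}\int\chi y^2dz=-\int\chi'\Big(3y_z^2-\frac23y^3\Big)dz+\int(\chi'''+\chi')y^2dz .
\end{align*}
By Lemma \ref{lem:nodal}, for almost every $t$ the function $m(r):=\ve\psi_s(t,\ve r)/\psi(t,\ve r)$ belongs to $H^2_{\rm loc}(0,1)$. With $u:=m'+m^2$, the equation for $\psi$ says that $y=-6\ve^{-2}u-\frac32$. In particular $y^3\le-216\ve^{-6}u^3$, and therefore
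\begin{align*}
3y_z^2-\tfrac23y^3\ge72\ve^{-6}(u'^2+2u^3),\qquad y^2\le C\ve^{-4}(u^2+1).
\end{align*}
By Lemma \ref{lem:miura},
\begin{align*}
\vr_*\frac d{dt}\int\chi y^2dz\le\ve^{-6}\Big(-72\int\eta^6(u'^2+2u^3)\,dr+C\int\eta^4u^2dr+C\Big)\le C\ve^{-6}.
\end{align*}
Since $T=\vr_*\ve^3$, this and \eqref{eq:ends} give $\int_Wy(t)^2dz\le C\ve^{-3}$ on $[0,T]$. It remains to integrate in time.
\end{proof}

\subsection{An a priori bound independent of the control}

\begin{proposition}\label{prop:apriori}
There exists $c_0\in(0,1)$ such that the following holds for every $\alpha\in(\beta,\Lambda)$, with $C$ depending on $\alpha$. If $T\le c_0$, $T^{-1/3}\le R\le c_0T^{-1/2}$, and $\norm{y(t)}_{L^2(\beta,\Lambda)}\le R$ for $t=0$ and $t=T$, then
\begin{align*}
\max_{0\le t\le T}\norm{y(t)}_{L^2(\alpha,\Lambda)}^2\le CR^3,\qquad\int_0^T\norm{y(t)}_{L^\infty(\alpha,\Lambda)}^2dt\le CR^2 .
\end{align*}
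\end{proposition}

\begin{proof}
Choose $c_0$ so small that \eqref{eq:ends} holds. Note that $R\ge1$. Fix $\beta<\alpha_1<\alpha_2<\alpha$.

\emph{Step 1. Flux of mass.} Let $\vartheta$ be smooth, with $\vartheta(0)=0$ and $\vartheta=1$ on $[1/2,\infty)$. We use \eqref{eq:mass} with $\phi(z)=(z-\alpha_1)_+^6\,\vartheta((\Lambda-z)/\ve)$. Since $f=0$ on the support of $\phi$,
\begin{align*}
\int_0^T\!\!\int\Big(\frac12\phi'y^2+(\phi'''+\phi')y\Big)dz\,dt=\Big[\int\vr\phi y\,dz\Big]_{t=0}^{t=T}\le CR .
\end{align*}
Outside $W$ we have $\phi=(z-\alpha_1)_+^6$, and by Young's inequality the integrand is at least $(z-\alpha_1)_+^5y^2-C$. On $W$ its absolute value is at most $C\ve^{-1}y^2+C\ve^{-5}$. By Lemma \ref{lem:wall}, the contribution of $W$ is therefore at most $C\ve^{-1}+CT\ve^{-4}\le CT^{-1/3}\le CR$. Using Lemma \ref{lem:wall} once more for the integral of $y^2$ over $W$, we conclude that
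\begin{align}\label{eq:mu}
\int_0^T\mu(t)\,dt\le CR,\qquad\text{where }\mu(t):=\int_{\alpha_2}^\Lambda y(t,z)^2dz .
\end{align}

\emph{Step 2. Local energy.} Let $\xi:=(z-\alpha_2)_+$ and
\begin{align*}
E:=\int\vr\xi^6y^2dz,\qquad D:=\int\xi^5y_z^2dz,\qquad G:=\int\xi^3y^2dz .
\end{align*}
Identity \eqref{eq:energy} with $\chi=\xi^6$ gives $E'+18D\le CG+4\norm{\xi^2y}_{L^\infty}G$. Moreover
\begin{align*}
\norm{\xi^2y}_{L^\infty}^2\le\int|(\xi^4y^2)_z|\,dz\le4G+2G^{1/2}D^{1/2}.
\end{align*}
Young's inequality then yields $E'+D\le C(G+G^{5/3})$. Now $G\le C\mu$, and H\"older's inequality gives $G\le C\int\xi^{12/5}y^2dz\le CE^{2/5}\mu^{3/5}$. Thus
\begin{align*}
E'+D\le C\mu\,(1+E)^{2/3}.
\end{align*}
By \eqref{eq:mu} and $E(0)\le CR^2$, we first get $(1+E)^{1/3}\le CR$ on $[0,T]$, and then $\int_0^TD\,dt\le CR^3$. The first assertion follows. For the second, use $\norm{y}_{L^\infty(\alpha,\Lambda)}^2\le C\mu^{1/2}D^{1/2}$ and the Cauchy-Schwarz inequality in time.
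\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}
Fix $\beta<\beta_1<\beta_2<\beta_3:=z(b')$ and put $\delta:=\beta_3-\beta_2$. For a small $\kappa>0$ with $\kappa^2\le c_0$, to be chosen below, set
\begin{align*}
\sigma:=\kappa T^{-1/2},\qquad R:=\kappa^2T^{-1/2}.
\end{align*}
Suppose that the first alternative of the theorem fails. If $c$ is small enough in terms of $\kappa$, then $\sigma\ge1$, and Proposition \ref{prop:apriori} applies with $\alpha=\beta_1$ to both $y$ and $\bar y$. For $\bar y$ we use that $\norm{\bar y(T)}\le\norm{y_0}$.

Let $w:=y-\bar y$ and $a:=(y+\bar y)/2$. Then $w(0)=0$ and $\vr w_t+w_{zzz}+w_z=-(aw)_z$ on $(\beta,\Lambda)$. Take a smooth nondecreasing $\zeta$ with $\zeta=0$ for $z\le\beta_1$ and $\zeta=1$ for $z\ge\beta_2$, and let $\chi:=\zeta e^{\sigma(z-\beta_2)}$. Since the exponential is at most $1$ on the support of $\zeta'$,
\begin{align*}
\chi'\ge\sigma\chi,\qquad|\chi^{(k)}|\le\sigma^k\big(\chi+C\one_{(\beta_1,\beta_2)}\big)\quad(k=1,3).
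\end{align*}
For $E:=\int\vr\chi w^2dz$, identity \eqref{eq:energy} reads
\begin{align*}
E'+3\int\chi'w_z^2=\int(\chi'''+\chi')w^2+2\int\chi'aw^2+2\int\chi aww_z .
\end{align*}
We have $2\chi|aww_z|\le\chi'w_z^2+\sigma^{-1}\chi a^2w^2$ and $2\sigma|a|\le\sigma^3+\sigma^{-1}a^2$. With the first bound of Proposition \ref{prop:apriori}, this gives
\begin{align*}
E'\le C\big(\sigma^3+\sigma^{-1}\norm{a}_{L^\infty(\beta_1,\Lambda)}^2\big)(E+R^3).
\end{align*}
Now $\sigma^3T=\sigma^{-1}R^2=\kappa^3T^{-1/2}$. Gr\"onwall's lemma and the second bound of Proposition \ref{prop:apriori} give $E\le R^3\exp(C_1\kappa^3/\sqrt T)$ on $[0,T]$, with $C_1$ independent of $\kappa$. As $\chi\ge e^{\sigma\delta}$ on $(\beta_3,\Lambda)$,
\begin{align*}
\int_{\beta_3}^\Lambda\vr\,w(t)^2dz\le\kappa^6T^{-3/2}\exp\Big(\frac{C_1\kappa^3-\delta\kappa}{\sqrt T}\Big),\qquad0\le t\le T .
\end{align*}
We fix $\kappa$ with $C_1\kappa^2\le\delta/2$. The second alternative then holds once $c$ is small enough.\qed

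\begin{proof}[Proof of Corollary \ref{cor:rigid}]
Otherwise there are $T_n\to0$ and trajectories $y_n$ issued from $y_0$ with $y_n(T_n)\to y_1$ in $L^2$. These final states are bounded. Hence, for each $b'>b$, the second alternative of Theorem \ref{thm:rigid} holds for large $n$. Since $\bar y(T_n)\to y_0$, we get $y_1=y_0$ on $(b',L)$ for every $b'>b$, a contradiction.
\end{proof}

\section{The minimal time}\label{S5}

\subsection{Lower bounds}
Assertion (2) of Theorem \ref{thm:time} is Corollary \ref{cor:rigid} with $y_1=0$.

For the lower bound in (1), take $y_0$ equal to a constant $K>0$. Then $\psi_{y_0}(s)=k^{-1}\sin(ks)$ with $k^2=\frac14+\frac K6$, while $\psi_0(s)=2\sin(s/2)$. Theorem \ref{thm:mono} gives
\begin{align*}
\T(y_0)\ge\frac{\vr_*}4\big(\M_{\ell_0}(0)-\M_{\ell_0}(y_0)\big)\ge\vr_*\int_0^{\ell_0}\Big(1-\frac s{\ell_0}\Big)^4\sin^2\frac s2\,ds-\frac{\vr_*\ell_0}{4k^2},
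\end{align*}
and we let $K\to\infty$.

For the lower bound in (3), we use the original variable $x$. Choose $b'>b$ with $d:=\norm{y_0}_{L^2(b',L)}>0$. By \eqref{eq:small}, the uncontrolled solution issued from $ry_0$ is $rS(t)y_0+O(r^2)$ in $L^2$. Hence there are $T_1,r_1>0$, depending on $y_0$, such that its $L^2(b',L)$ norm is at least $rd/2$ for $t\le T_1$ and $r\le r_1$. We decrease $T_1$ and $r_1$ so that Theorem \ref{thm:rigid} applies. If $ry_0$ is steered to zero in a time $T\le T_1$, then $rd/2\le e^{-c/\sqrt T}$. Thus, for small $r$,
\begin{align*}
\T(ry_0)\ge\min\Big\{T_1,\ \frac{c^2}{|\log(rd/2)|^2}\Big\}.
\end{align*}

\subsection{Control of small states}
We turn to the upper bounds, for which it is enough to treat configuration (I). Indeed, in configuration (B) we extend $p$ by $p_0$ and $y_0$ by zero to $(-1,L)$, and we control the extended system from $(-2/3,-1/3)$. The restriction of the solution to $(0,L)$ is a trajectory for (B). So from now on $h=0$, and $O$ is a non-empty open interval contained in $z(\omega)$.

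We need the cost of fast linear controls. Observability is known from the Carleman estimates of \cite{GG08,CPR15,Loy25} for the coefficients considered there. Since we need an arbitrary $p$ and the dependence on $T$, we give a direct proof. It combines analyticity in time, a series expansion as in the flatness method \cite{MRRR19}, and an iteration over time intervals as in \cite{Mil10,AEWZ14}.

\begin{lemma}\label{lem:analytic}
For $0<t\le1$ and $n\ge0$, we have $\norm{A^nS(t)w_0}\le e^{C/\sqrt t}(C/t)^nn!\,\norm{w_0}$.
\end{lemma}

\begin{proof}
For $\sigma\ge1$ put $\norm{w}_\sigma^2:=\int\vr e^{\sigma z}w^2dz$. Let $w_0\in D(A)$ and $w:=S(\cdot)w_0$. By \eqref{eq:energy} with $\chi=e^{\sigma z}$,
\begin{align}\label{eq:kato}
\norm{w(t_2)}_\sigma^2+\sigma\int_{t_1}^{t_2}\norm{w_z}_\sigma^2dt\le C\norm{w(t_1)}_\sigma^2,\qquad0\le t_1\le t_2\le\sigma^{-3}.
\end{align}
The same holds for $w_t=S(\cdot)Aw_0$.

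Let $0<\delta\le\min\{\Lambda,1/\sigma\}$, and split $(0,\Lambda)$ into intervals $I$ of length between $\delta/2$ and $\delta$. Let $\phi_I\in C_c^\infty(I)$ be a nonnegative rescaled bump function of integral one. The equation gives
\begin{align*}
\Big|\int\vr\phi_Iw_t\,dz\Big|=\Big|\int(\phi_I''+\phi_I)w_z\,dz\Big|\le C\delta^{-5/2}\norm{w_z}_{L^2(I)}.
\end{align*}
So, for almost every $t$, we have $|w_t|\le C\delta^{-5/2}\norm{w_z}_{L^2(I)}$ at some point of $I$. We integrate $w_{tz}$ from that point and sum over $I$. As the weight varies by a bounded factor on each $I$, we obtain
\begin{align*}
\norm{w_t}_\sigma^2\le C\delta^2\norm{w_{tz}}_\sigma^2+C\delta^{-4}\norm{w_z}_\sigma^2 .
\end{align*}
Set $g(t):=\norm{w_t(t)}_\sigma^2$. For $t\le\sigma^{-3}$, the last inequality and \eqref{eq:kato} give
\begin{align*}
tg(t)\le C\int_{t/2}^tg\le C\sigma^{-1}\big(\delta^2g(t/2)+\delta^{-4}\norm{w_0}_\sigma^2\big).
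\end{align*}
Take $\delta^2=\kappa\sigma t$, which is allowed if $\kappa\le\min\{1,\Lambda^2\}$. The finite number $H:=\sup_{0<t\le\sigma^{-3}}(\sigma t)^3g(t)$ then satisfies $H\le C\kappa H+C\kappa^{-2}\norm{w_0}_\sigma^2$. For a small fixed $\kappa$ we get $H\le C\norm{w_0}_\sigma^2$. In particular,
\begin{align*}
\norm{AS(\sigma^{-3})w_0}_\sigma\le C\sigma^3\norm{w_0}_\sigma,
\end{align*}
and this extends to all $w_0\in L^2$ by density.

For $n\ge1$ write $A^nS(t)=(AS(t/n))^n$ and choose $\sigma=(n/t)^{1/3}$. Returning to the norm $\norm{\cdot}$ costs a factor $e^{\sigma\Lambda/2}$. The lemma follows from $\sigma\le n+t^{-1/2}$ and $n^n\le e^nn!$.
\end{proof}

\begin{lemma}\label{lem:obs}
For $0<T\le1$, we have $\norm{S(T)w_0}\le e^{C/\sqrt T}\norm{S(\cdot)w_0}_{L^2((0,T)\times O)}$.
\end{lemma}

\begin{proof}
Let $w:=S(\cdot)w_0$. We first prove that, for some $\theta\in(0,1)$ and all $\tau\in(0,1]$,
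\begin{align}\label{eq:holder}
\norm{w(\tau)}\le e^{C/\sqrt\tau}\,\mathcal O_\tau^{\theta}\,\norm{w_0}^{1-\theta},\qquad\mathcal O_\tau:=\norm{w}_{L^2((0,\tau)\times O)}.
\end{align}
For this we may assume $\norm{w_0}=1$. Put $w_n:=\partial_t^nw(\tau)=A^nS(\tau)w_0$.

\emph{Step 1. Smallness on $O$.} By Lemma \ref{lem:analytic}, there is a fixed $\kappa\in(0,1/2)$ such that the Taylor series of $w$ at $\tau$ converges on the complex disc $|t-\tau|\le2\kappa\tau$, is bounded there by $e^{C/\sqrt\tau}$, and equals $w$ on the segment $[\tau-\kappa\tau,\tau]$. The primitive $\int_\tau^tw$ has $L^2(O)$ norm at most $e^{C/\sqrt\tau}$ on the disc, and at most $\mathcal O_\tau$ on the segment. The logarithm of this norm is subharmonic. By the two-constants theorem, the norm is at most $e^{C/\sqrt\tau}\mathcal O_\tau^\theta$ for $|t-\tau|\le\kappa\tau$, with an absolute constant $\theta$. Cauchy's inequalities give
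\begin{align}\label{eq:cauchy}
\norm{w_n}_{L^2(O)}\le(n+1)!\,(\kappa\tau)^{-n-1}e^{C/\sqrt\tau}\mathcal O_\tau^\theta .
\end{align}

\emph{Step 2. Propagation in space.} Fix $z_0\in O$ and let
\begin{align*}
\mathcal Vg(z):=-\int_{z_0}^z\big(1-\cos(z-r)\big)\vr(r)g(r)\,dr .
\end{align*}
The kernel is bounded by $C|z-r|^2$, so $\mathcal V^n$ has norm at most $C^n/(3n)!$ on $L^2(0,\Lambda)$. Since $w_n'''+w_n'=-\vr w_{n+1}$, the function $P_n:=w_n-\mathcal Vw_{n+1}$ lies in the span of $1$, $\cos z$ and $\sin z$. All norms on this space are equivalent, and $\mathcal V$ also acts on $L^2(O)$. Hence
\begin{align*}
\norm{P_n}\le C\big(\norm{w_n}_{L^2(O)}+\norm{w_{n+1}}_{L^2(O)}\big).
\end{align*}
By iteration, $w(\tau)=\sum_{n<k}\mathcal V^nP_n+\mathcal V^kw_k$, and the last term tends to zero by Lemma \ref{lem:analytic}. Using \eqref{eq:cauchy} and $n!\,(2n)!\le(3n)!$, we find
\begin{align*}
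\norm{w(\tau)}\le e^{C/\sqrt\tau}\mathcal O_\tau^\theta\,\tau^{-2}\sum_{n\ge0}\frac{(C/\tau)^n}{(2n)!}.
\end{align*}
The series is at most $e^{\sqrt{C/\tau}}$, and \eqref{eq:holder} follows.

\emph{Step 3. Iteration in time.} Let $t_k:=(1-\theta)^kT$. Applied on $(t_{k+1},t_k)$, inequality \eqref{eq:holder} gives $\norm{w(t_k)}\le e^{C/\sqrt{t_k}}\mathcal O_T^\theta\norm{w(t_{k+1})}^{1-\theta}$. Therefore, for every $n\ge1$,
\begin{align*}
\norm{w(T)}\le\exp\Big(\frac C{\sqrt T}\sum_{k\ge0}(1-\theta)^{k/2}\Big)\,\mathcal O_T^{1-(1-\theta)^n}\norm{w(0)}^{(1-\theta)^n}.
\end{align*}
We conclude by letting $n\to\infty$.
\end{proof}

We pass to the nonlinear equation by a time iteration in the spirit of \cite{LTT13}.

\begin{proposition}\label{prop:local}
There exists $C>0$ such that, for $0<T\le1$, every $y_0$ with $\norm{y_0}\le e^{-C/\sqrt T}$ can be steered to zero in time $T$.
\end{proposition}

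\begin{proof}
By reflection, Lemma \ref{lem:obs} also holds for the adjoint semigroup. By duality, the linear system is steered from $y_0$ to zero in time $\tau\le1$ by a force $f$ supported in $O$, with $\norm{f}_{L^2((0,\tau)\times O)}\le e^{C/\sqrt\tau}\norm{y_0}$. We use the same $f$ in \eqref{eq:kdvz}. By \eqref{eq:small}, there exists $C_0$ such that $\nu:=e^{C_0/\sqrt\tau}\norm{y_0}\le1$ implies
\begin{align*}
\norm{f}_{L^2((0,\tau)\times O)}+\norm{y}_{\X_\tau}\le\nu,\qquad\norm{y(\tau)}\le\nu^2 .
\end{align*}
Apply this on consecutive intervals of lengths $\tau_k=2^{-k}T$, $k\ge1$, and put $\lambda_k:=C_0/\sqrt{\tau_k}$. If the state has norm at most $e^{-4\lambda_k}$ at the beginning of the $k$th interval, then it has norm at most $e^{-6\lambda_k}\le e^{-4\lambda_{k+1}}$ at its end. So the process continues indefinitely when $\norm{y_0}\le e^{-4\lambda_1}$. On the $k$th interval the norms of the force and of the solution are at most $e^{-3\lambda_k}$, which is summable. The concatenation is a trajectory with $y(T)=0$.
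\end{proof}

\subsection{Control of large states}
Here the nonlinearity helps. The flux of mass is quadratic while the mass is linear, and this forces a large solution to be large in $O$ after a very short time.

\begin{lemma}\label{lem:infinity}
There exist $R_0,T_2>0$ such that every $y_0\in L^2$ can be steered into the ball $\{\norm{y}\le R_0\}$ in a time at most $T_2$.
\end{lemma}

\begin{proof}
Let $R:=\norm{y_0}$ and $\tau\in(0,1]$. On $(0,\tau)$ we use the force $f=-\tau^{-1}\one_Oy$. With $\Delta:=R^2-\norm{y(\tau)}^2$, identity \eqref{eq:L2} shows that $\norm{y(t)}$ is nonincreasing and
\begin{align*}
\int_0^\tau y_z(t,0)^2dt+\frac2\tau\int_0^\tau\!\!\int_Oy^2dz\,dt=\Delta\le R^2 .
\end{align*}
Choose a smooth $\phi$ with $\phi(0)=\phi(\Lambda)=0$ and $\phi'=1$ outside $O$. By \eqref{eq:mass},
\begin{align*}
\frac12\int_0^\tau\!\!\int\phi'y^2=\Big[\int\vr\phi y\Big]_0^\tau+\int_0^\tau y_z(t,0)\,dt-\int_0^\tau\!\!\int(\phi'''+\phi')y+\frac1\tau\int_0^\tau\!\!\int_O\phi y .
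\end{align*}
Each term on the right is at most $CR$, by the Cauchy-Schwarz inequality. Hence there exists $C_2$, independent of $\tau$ and $R$, such that
\begin{align*}
\tau\norm{y(\tau)}^2\le\int_0^\tau\norm{y}^2dt\le C_2(R+\tau\Delta).
\end{align*}
Put $R_0:=2C_2$. If $R\ge R_0$, we take $\tau=R_0/R$ and obtain
\begin{align*}
\norm{y(\tau)}\le\lambda R,\qquad\lambda^2:=\frac{C_2+1/2}{C_2+1}<1 .
\end{align*}
We repeat this step until the norm is at most $R_0$, which takes finitely many steps. Each duration is at most $\lambda$ times the next one, and the last is at most $1$. The total time is at most $T_2:=1/(1-\lambda)$.
\end{proof}

The next lemma follows the compactness-uniqueness scheme of \cite{PVZ02,Paz05,RZ06}.

\begin{lemma}\label{lem:decay}
For all $R,r>0$ there exists $T_3$ such that the solution of \eqref{eq:kdvz} with $h=0$, $f=-\one_Oy$ and $\norm{y_0}\le R$ satisfies $\norm{y(T_3)}\le r$.
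\end{lemma}

\begin{proof}
Otherwise there are solutions with $r<\norm{y_n(t)}\le R$ on $[0,2n^2]$. By \eqref{eq:L2}, there is a time interval of length $2n$ on which $\iint_Oy_n^2\le R^2/n$. We translate it to $(-n,n)$. By Section \ref{S2:cauchy}, $y_n$ is bounded in $L^2(t,t+1;H^1)$ uniformly in $t$ and $n$. By the equation, $\vr\,\partial_ty_n$ is bounded in $L^2(t,t+1;H^{-2})$.

By the Aubin-Lions lemma, a subsequence converges in $L^2_{\rm loc}(\R;L^2)$. The limit $y$ vanishes on $\R\times O$, satisfies the hypotheses of Lemma \ref{lem:ucp}, and has $\norm{y(t)}\ge r$ almost everywhere. This contradicts that lemma.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:time}]
The upper bound in (3) follows from Proposition \ref{prop:local}. Let $r$ be the radius given by that proposition for $T=1$, and let $T_3$ be given by Lemma \ref{lem:decay} for $R=R_0$. Applying Lemma \ref{lem:infinity}, Lemma \ref{lem:decay} and Proposition \ref{prop:local} in turn, we steer any $y_0$ to zero in a time at most $T_2+T_3+1$. Hence $T_*<+\infty$.
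\end{proof}

\section{Concluding remarks}\label{S6}

\subsection{Scope of the obstruction}
Sections \ref{S3} and \ref{S4} use only the equation on $(b,L)$ and the two boundary conditions at $x=L$. The negative results therefore persist if $h$ and $v$ act together, or if the left boundary condition is replaced by another one. They also rule out global stabilization in a time less than $T_*$ by any feedback law whose closed-loop solutions are trajectories. Thus the result of \cite{Xia18} has no global counterpart in the energy class.

\subsection{Questions left open}
A force acting up to $x=L$ destroys \eqref{eq:lax}. In particular, we do not settle the question raised by Robin \cite[Section 6.1]{Rob22}, which is whether Chapouly's uniform force gives small-time global null controllability without the right Dirichlet control. We also do not know the value of $T_*$, or whether every uncontrolled trajectory of \eqref{eq:kdv}, and not only zero, can be reached from every state in large time.

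\appendix
\section{Auxiliary results}

\subsection{Coercivity on the range of the Miura map}

\begin{lemma}\label{lem:miura}
Let $\eta\in C_c^\infty(0,1)$ be nonnegative and let $K>0$. There exists $C=C(\eta,K)$ such that, for all real $m\in H^2_{\rm loc}(0,1)$, the function $u=m'+m^2$ satisfies
\begin{align*}
K\int\eta^4u^2\le\int\eta^6(u'^2+2u^3)+C .
\end{align*}
\end{lemma}

\begin{proof}
Expanding both sides, one checks that
\begin{align*}
u'^2+2u^3=m''^2+10m^2m'^2+2m^6+\Big(2mm'^2+\frac65m^5\Big)'.
\end{align*}
Let $Q:=1+\int\eta^6(m''^2+m^2m'^2+m^6)$. By H\"older's inequality, $\int\eta^k|m|^k\le Q^{k/6}$ for $k\le6$. Since $|(\eta^4)''|\le C\eta^2$,
\begin{align*}
\int\eta^4m'^2=-\int\eta^4mm''+\frac12\int(\eta^4)''m^2\le CQ^{2/3}.
\end{align*}
Hence $\int\eta^4u^2\le CQ^{2/3}$ and $\int\eta^5|m|m'^2\le Q^{1/2}\big(\int\eta^4m'^2\big)^{1/2}\le CQ^{5/6}$. We multiply the first identity by $\eta^6$ and integrate its last term by parts, using $|(\eta^6)'|\le C\eta^5$. This gives
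\begin{align*}
\int\eta^6(u'^2+2u^3)-K\int\eta^4u^2\ge Q-1-CQ^{5/6},
\end{align*}
and the right-hand side is bounded from below.
\end{proof}

\subsection{Unique continuation in the energy class}
We use Tr\`eves' inequality, as Saut and Scheurer do in \cite{SS87}. Applying it to a primitive of $y$ avoids any need for further regularity.

\begin{lemma}\label{lem:ucp}
Let $y\in L^\infty(\R;L^2(0,\Lambda))$ satisfy $\sup_{t\in\R}\int_t^{t+1}\norm{y_z}^2dt'<\infty$ and solve $\vr y_t+y_{zzz}+y_z+yy_z=0$ in $\mathcal D'(\R\times(0,\Lambda))$. If $y=0$ on $\R\times O$ for a non-empty open interval $O$, then $y=0$.
\end{lemma}

\begin{proof}
The reflection $(t,z)\mapsto(-t,\Lambda-z)$ preserves the form of the equation. So it suffices to show that if $y$ vanishes in a strip just to the left of a point $z_*\in(0,\Lambda)$, then it vanishes in a strip just to the right of $z_*$.

Choose $\delta>0$ such that $y=0$ for $z\in(z_*-\delta,z_*)$ and $\vr$ equals a constant $\vr_+$ on $(z_*,z_*+\delta)$. Let $P:=\vr_+\partial_t+\partial_z^3$ and $Y:=\int_{z_*}^zy\,dz'$. For $|z-z_*|<\delta$, the distribution $PY+(1+y/2)Y_z$ is independent of $z$ and vanishes for $z<z_*$. Hence it is zero.

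Let $\zeta$ be smooth, equal to $1$ for $z\le z_*+\delta/2$ and to $0$ for $z\ge z_*+3\delta/4$. Put $U:=\zeta Y/\cosh t$ for $|z-z_*|<\delta$, and $U:=0$ elsewhere. Then $U\in L^2(\R;H^2(\R))$ and
\begin{align}\label{eq:PU}
PU=-\vr_+(\tanh t)\,U-(1+y/2)U_z+G,
\end{align}
where $G\in L^2(\R^2)$ is supported in $\{z_*+\delta/2\le z\le z_*+\delta\}$. In particular $PU\in L^2(\R^2)$.

Let $\xi:=z-z_*-\delta$ and $\sigma\ge1$. In $L^2(e^{\sigma\xi^2}dz)$, the adjoint of $\mathcal D=\partial_z-\mu$, with $\mu\in\mathbb C$, is $-\partial_z-2\sigma\xi-\bar\mu$. So $\mathcal D^*\mathcal D-\mathcal D\mathcal D^*=2\sigma$, and $\mathcal D$ is bounded from below by $\sqrt{2\sigma}$ on compactly supported $H^1$ functions. After a Fourier transform in $t$, the operator $P$ is a product $\mathcal D_1\mathcal D_2\mathcal D_3$ of three such commuting factors, and $\mathcal D_1\mathcal D_2+\mathcal D_2\mathcal D_3+\mathcal D_1\mathcal D_3=3\partial_z^2$. Writing $|\cdot|_\sigma$ for the norm of $L^2(e^{\sigma\xi^2}dz\,dt)$, we deduce that
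\begin{align*}
|PU|_\sigma\ge(2\sigma)^{1/2}|U_{zz}|_\sigma\ge2\sigma|U_z|_\sigma\ge(2\sigma)^{3/2}|U|_\sigma .
\end{align*}
Moreover, with constants depending on $y$,
\begin{align*}
|yU_z|_\sigma^2\le C\int_\R\sup_z\big(e^{\sigma\xi^2}U_z^2\big)dt\le C\big(|U_z|_\sigma|U_{zz}|_\sigma+\sigma|U_z|_\sigma^2\big)\le\frac C\sigma|PU|_\sigma^2 .
\end{align*}
For large $\sigma$, the first two terms on the right of \eqref{eq:PU} can thus be absorbed, and $|U|_\sigma\le|G|_\sigma\le Ce^{\sigma\delta^2/8}$. Letting $\sigma\to\infty$, we find that $U=0$ where $|\xi|>\delta/2$. Hence $y=0$ on $\R\times(z_*,z_*+\delta/2)$.
\end{proof}

\end{document}
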